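# No percolation at criticality for finite-range interlacements, massive Gaussian fields and Ising spin clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the percolation transition is continuous, in every dimension, for the vacant set of finite-range random interlacements, for level sets of the massive Gaussian free field, and for spin clusters of the Ising model above its critical temperature. The result also covers some Gaussian fields with polynomially decaying correlations. The main tool is a gluing inequality with arbitrary increasing events, conjectured by Flammant. We prove it for independent percolation and transport it to dependent models along a Gibbs sampler. The case of interlacements with infinite trajectories remains open.

## 1. Introduction

The vacant set $\mathcal V^u$ of random interlacements is now well understood away from its critical point $u_*$. The transition is sharp [DGRST], and Goswami, Rodriguez and Shulzhenko [GRS1, GRS2] determined the decay of the truncated two-point function for every $u\ne u_*$. For $d=3$ the decay rate has prefactor $\frac\pi3(\sqrt u-\sqrt{u_*})^2$, which vanishes at $u_*$.

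The basic remaining question, for this model and its relatives, is whether there is an infinite cluster at the critical point. We answer it for three families of dependent site percolation models on $\mathbb Z^d$.

**(I) Poisson obstacles.** Let $\nu$ be finite nonnegative weights on the nonempty subsets of $\mathbb Z^d$ of diameter at most $r_0$. Assume that $\nu$ is invariant under lattice automorphisms and that $\nu(\{0\})>0$. Take a Poisson process of sets with intensity $u\nu$, where $u>0$. A site is open if it is not covered.

This includes, for every $L$, the vacant set $\mathcal V^{u,L}$ of the finite-range interlacements used in [DGRST] to approximate $\mathcal V^u$. Its obstacles are the ranges of lazy random walks of length $L$. A lazy walk can stay put, so $\nu(\{0\})>0$.

**(II) Gaussian fields.** Let $J:\mathbb Z^d\to[0,\infty)$ be invariant under the lattice automorphisms fixing $0$, with
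$$J(0)=0,\qquad \rho:=\sum_xJ(x)<1,\qquad \sum_x|x|^dJ(x)<\infty .$$
Write $J_{xy}=J(y-x)$, and let $\varphi$ be the centred Gaussian field with covariance $(I-J)^{-1}$. A site $x$ is open if $\varphi_x\ge h$. Nearest-neighbour $J$ gives the massive free field, with any positive mass.

**(III) The Ising model.** Take the nearest-neighbour ferromagnet at fixed $\beta<\beta_c(d)$, with external field $h\in\mathbb R$. A site is open if its spin is $+1$.

Write $t$ for the parameter $u$ or $h$, and $\theta(t)$ for the probability that $0$ lies in an infinite open cluster. The function $\theta$ is monotone, and standard Peierls arguments give a nontrivial critical point $t_c$.

**Theorem 1.** *Let $d\ge2$ and consider any of the models (I)–(III). If $\theta(t_0)>0$, there is a slab $\mathbb Z^2\times[-N,N]^{d-2}$ which contains an infinite open cluster with positive probability for every $t$ in a neighbourhood of $t_0$. Consequently*
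$$\theta(t_c)=0,$$
*and $\theta$ is continuous at $t_c$.*

Family (II) also contains, up to scaling, the restriction to $\mathbb Z^d$ of the massless free field on $\mathbb Z^D$ when $D\ge 2d+3$. Indeed, its covariance is $(I-K)^{-1}$, where $K(x)$ is the probability that simple random walk from $0$ first returns to $\mathbb Z^d$ at $x$. Transience of the other coordinates gives $\sum_x K(x)<1$, and $K(x)\le C|x|^{2-D}$. So we may take $J=K\mathbf 1_{x\ne0}/(1-K(0))$.

### Previous results

For Bernoulli percolation, Kozma and Nitzan [KN] reduced $\theta(p_c)=0$ to the gluing inequality
$$P(o\leftrightarrow b)\ge P(o\leftrightarrow A)\min_{a\in A}P(a\leftrightarrow b).$$
This programme was completed in 2026 [Le, BR, OA]; see [Bl, Go, Jo] for expositions and further proofs. The inequality extends to independent hyperedges [OA, Bl] and to the random-cluster model [JLS]. Continuity has also been proved for some independent long-range models [Pe].

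These proofs of the inequality use the fact that, given a cluster, the rest of the configuration is the same model on the remaining graph. This fails for (I)–(III). For example, a vacant cluster repels obstacles and so changes the law around it. To our knowledge, continuity for dependent models of these kinds was known only in the plane (see [Ba]), and Theorem 1 is new for every $d\geq3$.

Flammant [Fl] conjectured a gluing inequality in which the events $\{a\leftrightarrow b\}$ are replaced by arbitrary increasing events. He proved it for planar graphs with $o$ and $A$ on the outer face. We prove it in general.

A *network* is a finite directed graph with vertex set $V$, a set $S\subset V$ of sources and a set $A\subset V$ of terminals. Each vertex is open or closed. A path is open if all its vertices, including its endpoints, are open. Let $\mathcal C$ be the set of vertices reached from $S$ by open directed paths.

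**Theorem 2.** *Suppose the vertex states $\omega=(\omega_v)$ of a network are independent, and let $0<\delta<1$. For $a\in A$, let $F_a$ be an event such that $P(F_a\mid\omega)$ is increasing in $\omega$ and $P(F_a)\ge1-\delta$. Then*
$$P\big(F_a\text{ holds for some }a\in A\cap\mathcal C\big)\ \ge\ \Big(1-\frac8{\sqrt{\log(1/\delta)}}\Big)\,P(A\cap\mathcal C\neq\emptyset).$$

Subdividing edges gives the bond version, which is Flammant's conjecture.

Allowing arbitrary increasing events is what lets us treat dependence. Averaging a connection event over some variables does not give a connection event, but it does preserve monotonicity. We can therefore apply Theorem 2 at each step of a Gibbs sampler (Section 3). Section 4 deduces continuity by a renormalisation in the spirit of [GM, KN], and Section 5 checks the hypotheses for the three models. We do not use the Kozma–Nitzan inequality.

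**What is not proved.** Theorem 1 does not cover $\mathcal V^u$ itself, or the massless free field on the whole lattice. Our estimates are not uniform as $L\to\infty$ or $\rho\to1$.

## 2. Proof of Theorem 2

### 2.1 A correlation inequality

Let $G(S,Y)$ be the probability that no open directed path leads from $S$ to $Y$. The following is a form of the inequalities in [BK, BHK]. We include the proof, which follows their method.

**Lemma 3.** *For independent vertex states,*
$$G(S,Y)\,G(S',Y')\le G(S\cup S',Y\cap Y')\,G(S\cap S',Y\cup Y').$$

*Proof.* We use induction on $|V|$. If $S\cap S'$ and $Y\cap Y'$ are both empty, the right side is $1$. Otherwise, reversing all arrows if necessary, we may pick $z\in S\cap S'$.

Let $N$ be the set of out-neighbours of $z$ other than $z$, and let $G^-$ refer to the graph without $z$. Given that $z$ is closed or open, $G(S,Y)$ becomes, respectively,
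$$g_0(S,Y)=G^-(S\setminus z,Y\setminus z),\qquad g_1(S,Y)=\mathbf 1_{z\notin Y}\,G^-((S\setminus z)\cup N,Y\setminus z).$$
The induction hypothesis and the monotonicity of $G^-$ in its first argument give, for $i,j\in\{0,1\}$,
$$g_i(S,Y)\,g_j(S',Y')\le g_{i\vee j}(S\cup S',Y\cap Y')\,g_{i\wedge j}(S\cap S',Y\cup Y').$$
Here, if an indicator on the right vanishes, then so does one on the left. Now average over the state of $z$ using the four functions theorem [AD] on $\{0,1\}$. ∎

### 2.2 Exploring the cluster

Put $\ell=\log(1/\delta)$. We may assume $\ell>64$. Fix $\varepsilon\in(0,1)$. For each $a\in A$, add a vertex $a^*$ and an arrow $a\to a^*$. Let $a^*$ be open with probability $1-\varepsilon$, independently of everything else. These vertices only serve to keep logarithms finite.

Reveal, one at a time, the states of the vertices of $V$ that lie in $S$ or are out-neighbours of a revealed open vertex. The vertices $a^*$ are never revealed. When the exploration stops, $\mathcal C\subset V$ is known. At each stage define, for $Y\subset A$ and $a\in A$,
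$$\Phi(Y)=-\log P(\text{no }a^*\text{ with }a\in Y\text{ is reached}\mid\text{revealed states}),$$
$$m_a=P(F_a^c\mid\text{revealed states}),\qquad f_a=-\log(\delta+m_a).$$

Suppose $v$ is about to be revealed. If its state is deterministic, nothing changes. Otherwise, regard its probability $p$ of being open as a variable in $[0,1]$. The values of $\Phi$ and $f$ after the step are their values at $p=0$ or $p=1$. Dots denote derivatives in $p$. We need three facts.

**(a)** *For every $p$, the set function $\Phi$ is increasing and submodular, and $\Phi(\emptyset)=0$.*

Indeed, $e^{-\Phi(Y)}$ has the form $G(\tilde S,Y^*)$ in the graph of unrevealed vertices. Apply Lemma 3 with equal source sets.

**(b)** *We have $\ddot\Phi(Y)=\dot\Phi(Y)^2$, and $\dot\Phi(Y)$ is increasing in $Y$.*

In the graph of unrevealed vertices other than $v$,
$$e^{-\Phi(Y)}=(1-p)\,G(S^0,Y^*)+p\,G(S^1,Y^*)$$
for source sets $S^0\subset S^1$. By Lemma 3, the ratio $q_Y=G(S^1,Y^*)/G(S^0,Y^*)\in(0,1]$ is decreasing in $Y$. Both claims follow from
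$$\dot\Phi(Y)=\frac{1-q_Y}{1-p(1-q_Y)}.$$

**(c)** *We have $\dot f_a\ge0$ and $\ddot f_a=\dot f_a^{\,2}$.*

This holds because $m_a$ is affine and decreasing in $p$.

### 2.3 A submartingale

Set $r=2\sqrt{\pi\ell}$ and $\gamma=1-4\pi/r\in(0,1)$. Let $\chi$ be the $C^2$ function equal to $0$ on $(-\infty,0]$ and to $1$ on $[r,\infty)$, with $\chi'(x)=\frac2r\sin^2(\pi x/r)$ on $[0,r]$. Then
$$\int_0^r\frac{(\chi'')^2}{\chi'}=\Big(\frac{2\pi}r\Big)^2. \tag{1}$$
Define
$$M(\lambda)=\int_{\mathbb R}\Phi(\{a:f_a>s\})\,\chi'(s-\lambda)\,ds,\qquad U=\int_0^\infty\big(1-e^{-\gamma M(\lambda)}\big)\,d\lambda .$$
Note that $M(\lambda)=0$ for $\lambda\ge\ell$. One may think of $U$ as a smoothed expectation of the best score $f_a$ among the terminals that will be reached. The quantity $M(\lambda)$ is the Lovász extension [Lo] of $\Phi$ at the vector $(\chi(f_a-\lambda))_a$.

**Lemma 4.** *$U$ is a convex function of $p$. Hence $U$ is a submartingale along the exploration.*

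*Proof.* Fix $p_0\in(0,1)$ and list the terminals as $a_1,a_2,\dots$ in decreasing order of $f_a(p_0)$. Keep this order for all $p$, and put
$$w_{a_j}=\Phi(\{a_1,\dots,a_j\})-\Phi(\{a_1,\dots,a_{j-1}\}).$$
By (a) and (b), $w_a\ge0$ and $\dot w_a\ge0$. Submodularity gives $\sum_{a\in Y}w_a\le\Phi(Y)$, with equality when $Y$ is an initial segment of the list. Therefore
$$\hat M(\lambda):=\sum_aw_a\,\chi(f_a-\lambda)\le M(\lambda),$$
with equality at $p=p_0$.

Define $\hat U$ from $\hat M$ as $U$ is defined from $M$. It is a $C^2$ function of $p$ that touches $U$ from below at $p_0$. It suffices to show that its second derivative at $p_0$ is nonnegative. Indeed, for every $\eta>0$, the continuous function $U+\eta p^2$ minus an affine function then has no interior maximum, and this implies convexity.

Evaluate everything at $p_0$, with $\chi$ and its derivatives taken at $f_a-\lambda$. Introduce the following functions of $\lambda$:
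$$X=\sum_a\dot w_a\chi,\qquad Q=\sum_a\ddot w_a\chi,$$
$$D=\sum_aw_a\chi',\qquad Z=\sum_aw_a\chi'\dot f_a,\qquad H=\sum_aw_a\chi'\dot f_a^{\,2}.$$
They all vanish for $\lambda\ge\ell$. Primes on these functions denote derivatives in $\lambda$.

Let $\zeta(s)=\dot\Phi(\{a:f_a(p_0)>s\})$. By (b),
$$X=\int\zeta(s)\chi'(s-\lambda)\,ds,\qquad Q=\int\zeta(s)^2\chi'(s-\lambda)\,ds .$$
Cauchy–Schwarz and (1) give
$$X^2\le Q,\qquad |X'|\le\frac{2\pi}r\sqrt Q,\qquad Z^2\le DH. \tag{2}$$

The first $p$-derivative of $\hat M$ is $X+Z$. By (2),
$$(X+Z)^2\le Q+2|X|\sqrt{DH}+DH\le Q+DX^2+H+DH .$$
By (c) and $\dot w_a\geq 0$, the second $p$-derivative of $\hat M$ is
$$Q+2\sum_a\dot w_a\chi'\dot f_a+\sum_aw_a\chi''\dot f_a^{\,2}+\sum_aw_a\chi'\ddot f_a\ \ge\ Q-H'+H .$$
Put $E=e^{-\gamma\hat M}$, so that $E'=\gamma DE$. The last two displays give
$$\frac1\gamma\,\frac{d^2\hat U}{dp^2}\ \ge\ \int_0^\infty\Big[(1-\gamma)(Q+H)E-(HE)'-X^2E'\Big]\,d\lambda . \tag{3}$$

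The term $-(HE)'$ integrates to $H(0)E(0)\ge0$. For the last term, integration by parts and (2) give
$$\int_0^\infty X^2E'=-X(0)^2E(0)-\int_0^\infty2XX'E\ \le\ \frac{4\pi}r\int_0^\infty QE .$$
Since $4\pi/r=1-\gamma$, the right side of (3) is nonnegative. ∎

### 2.4 Conclusion

At the start, $f_a\ge\ell-\log2$ for every $a$. So $M(\lambda)=\Phi(A)$ for $\lambda\le\ell-\log2-r$. Using $1-x^\gamma\ge\gamma(1-x)$, we get
$$U_{\rm start}\ge(\ell-\log2-r)\,\gamma\,(1-\varepsilon)\,P(A\cap\mathcal C\ne\emptyset).$$

At the end, $\Phi(Y)=0$ whenever $Y\cap\mathcal C=\emptyset$. Hence $U_{\rm end}\le\max_{a\in A\cap\mathcal C}(f_a)_+$, where an empty maximum is $0$. Convexity of $m\mapsto-\log(\delta+m)$ gives $f_a\le\ell(1-m_a)$. Thus
$$U_{\rm end}\le\ell\,P\big(F_a\text{ holds for some }a\in A\cap\mathcal C\mid\text{revealed states}\big).$$

Take expectations, apply Lemma 4 and let $\varepsilon\to0$. Theorem 2 follows, because
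$$\gamma\Big(1-\frac{r+\log2}\ell\Big)\ge1-4\sqrt{\frac\pi\ell}-\frac{\log2}\ell\ge1-\frac8{\sqrt\ell}.\qquad ∎$$

## 3. Gluing for dependent variables

A *two-block system* is a random vector $\sigma=(\sigma^0,\sigma^1)$ with finitely many real coordinates and the following property. For $i=0,1$, given $\sigma^{1-i}$, the coordinates of $\sigma^i$ are independent, and their laws are stochastically increasing in $\sigma^{1-i}$.

Let $\mu$ be the law of $\sigma$, and let $E_i$ be the conditional expectation given $\sigma^{1-i}$. Thus $E_i$ resamples $\sigma^i$. It maps decreasing functions to decreasing functions.

Call the system *$k$-mixing* if $T=(E_0E_1)^k$ satisfies, for every event $B$ and every $0<\delta\le\frac1{16}$,
$$\mu(B)\le\delta\quad\Longrightarrow\quad\mu\big(T\mathbf 1_B>\delta^{1/4}\big)\le\delta^2 . \tag{4}$$
By Markov's inequality, (4) follows from the hypercontractive bound
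$$\|Tg\|_8\le\|g\|_2\qquad\text{for all }g\geq0. \tag{5}$$

**Theorem 5.** *Consider a network whose vertices are coordinates of a $k$-mixing two-block system. Let a vertex be open when its coordinate is at least a given threshold. Let $F_a$, $a\in A$, be increasing events with $\mu(F_a)\ge1-\delta$. Then*
$$\mu\big(A\cap\mathcal C\ne\emptyset,\ F_a\text{ fails for every }a\in A\cap\mathcal C\big)\le\frac{220\,k^{3/2}}{\sqrt{\log(1/\delta)}} .$$

*Proof.* We may assume $\delta\le1/16$. For a family of events $(B_a)$, put
$$\pi(B_a)=\mu(\sigma\notin B_a\text{ for some }a\in A\cap\mathcal C).$$
Let $g_a\ge0$ be decreasing functions, let $\tau>0$, and let $\eta\in(0,1)$. We claim that
$$\pi(\{g_a>\tau\})\ \ge\ \pi(\{E_ig_a>\eta\tau\})-\frac8{\sqrt{\log(1/\eta)}} . \tag{6}$$

To see this, condition on $\sigma^{1-i}$. The coordinates become independent, and the set $A'=\{a:E_ig_a\le\eta\tau\}$ becomes deterministic. For $a\in A'$, the increasing event $\{g_a\le\tau\}$ has conditional probability at least $1-\eta$, by Markov's inequality. Its probability given the vertex states is increasing, since the law of a coordinate given that it is open dominates its law given that it is closed. Theorem 2 with terminals $A'$ gives (6).

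Put $B_a=F_a^c$. Apply (6) $2k$ times, alternating $i=1$ and $i=0$. Start from $g_a=\mathbf 1_{B_a}$ and $\tau=\delta^{1/8}$, and use $\eta=\delta^{1/(16k)}$ at each step. This gives
$$\pi(B_a)\ge\pi(B_a')-\frac{64\,k^{3/2}}{\sqrt{\log(1/\delta)}},\qquad B'_a=\{T\mathbf 1_{B_a}>\delta^{1/4}\}.$$

The events $B'_a$ are decreasing, and $\mu(B_a')\le\delta^2$ by (4). So we can repeat the argument with $\delta^2,\delta^4,\dots$ in place of $\delta$. The total loss is at most
$$\frac{64\,k^{3/2}}{\sqrt{\log(1/\delta)}}\sum_{n\ge0}2^{-n/2}\le\frac{220\,k^{3/2}}{\sqrt{\log(1/\delta)}}.$$
The set $A$ is finite and the probabilities of the successive events tend to $0$. Hence the successive values of $\pi$ tend to $\mu(A\cap\mathcal C\ne\emptyset)$. ∎

## 4. From gluing to continuity

Distances on $\mathbb Z^d$ are in the sup norm. Write $\Lambda_n(z)$ for the cube of radius $n$ about $z$, and $\Lambda_n=\Lambda_n(0)$. Write $B^{+R}$ for the $R$-neighbourhood of $B$.

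Let $P_t$ be laws of a field $\eta=(\eta_x)_{x\in\mathbb Z^d}$ with values in a finite set, where $\eta_x$ determines whether $x$ is open. Assume that every finite pattern has positive probability. For a pattern $\xi$ on a finite set $W$, put $P_t^\xi=P_t(\,\cdot\mid\eta_W=\xi)$. Fix $t_0$, and write $P=P_{t_0}$ and $P^\xi=P_{t_0}^\xi$.

In the following hypotheses, all bounds are uniform in $W$ and $\xi$.

- **(H1) Symmetry.** Under $P$, the set of open sites is invariant under lattice automorphisms, ergodic and positively associated.
- **(H2) Finite energy.** There is $c>0$ such that $c\le P^\xi(x\text{ is open})\le1-c$ for $x\notin W$.
- **(H3) Mixing.** There is a function $\psi(r)=o(r^{-d})$ with the following property. Let $\xi'$ extend $\xi$ to $W'\supset W$. Let $F$ depend only on which sites of $\Lambda\cup W$ are open, where $\Lambda$ is finite and at distance at least $r\geq1$ from $W'\setminus W$. Then $|P^{\xi'}(F)-P^\xi(F)|\le|\Lambda|\,\psi(r)$.
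- **(H4) Gluing.** For each $\varepsilon>0$ there is $\delta>0$ with the following property. Take any network whose vertices are sites, with arbitrary arrows. Let $F_a$ be increasing local events of the open set with $P^\xi(F_a)\ge1-\delta$. Then
$$P^\xi(A\cap\mathcal C\ne\emptyset,\ F_a\text{ fails for every }a\in A\cap\mathcal C)\le\varepsilon .$$
- **(H5) Continuity.** As $t\to t_0$, the law of $\eta_x$ under $P_t^\xi$ converges to its law under $P^\xi$, uniformly in $x$, $W$ and $\xi$.

**Proposition 6.** *Assume (H1)–(H5) and $\theta(t_0)>0$. Then some slab $\mathbb Z^2\times[-N,N]^{d-2}$ contains an infinite cluster with positive $P_t$-probability for all $t$ near $t_0$.*

We write "$X\leftrightarrow Y$ in $D$" if an open nearest-neighbour path in $D$ joins $X$ to $Y$. Throughout this section $S=\Lambda_s$, where $s$ will be large.

**Lemma 7 (one step).** *For every $\varepsilon>0$ there is $\delta>0$, and then for every $s$ there is $R$, such that the following holds. Let $B$ be a rectangle with $B^{+R}\cap W=\emptyset$, let $D\supset B^{+R}$ be finite, and let $B'\subset\mathbb Z^d$. Suppose that*
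$$P^\xi(\Lambda_s(z)\leftrightarrow B'\text{ in }D)\ge1-\delta\qquad\text{for all }z\in B^{+R}.$$
*Then $P^\xi(S\leftrightarrow B\text{ in }D,\ S\not\leftrightarrow B'\text{ in }D)\le\varepsilon$.*

*Proof.* Take $\delta\le\varepsilon$ from (H4) applied with $\varepsilon/2$. If $0\in B^{+R}$, the assumption with $z=0$ gives the conclusion. Otherwise $S$ is disjoint from $B_j:=B^{+j}$ for $s\le j\le R-s$.

For each such $j$, partition $B_j$ into rectangular *tiles* whose sides have between $2s+1$ and $4s+1$ sites. Call a tile *contacted* if it is adjacent to a site connected to $S$ in $D\setminus B_j$. Let $N_j$ be the number of contacted tiles. If $S\leftrightarrow B$ in $D$, then $N_j\ge1$.

Condition further on $\eta$ in $D\setminus B_j$, and reveal the contacted tiles in turn. By (H2), each is entirely open with conditional probability at least $q=c^{(4s+1)^d}$. Each is also entirely closed with conditional probability at least $q$. If $N_j\geq1$ and all contacted tiles are entirely closed, then the event
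$$Z_j=\{N_j\ge1,\ S\not\leftrightarrow B_j\text{ in }D\}$$
occurs. Splitting according to whether $N_j>N$, we obtain for every $N$
$$P^\xi(N_j\ge1,\text{ no contacted tile is entirely open})\le(1-q)^N+q^{-N}P^\xi(Z_j). \tag{7}$$

The events $Z_j$ are disjoint, because $N_j\ge1$ implies $S\leftrightarrow B_{j+1}$ in $D$. So some $j$ has $P^\xi(Z_j)\le1/(R-2s)$. Choose $N$ and then $R$ so that (7) is at most $\varepsilon/2$ for such a $j$, and fix this $j$.

Build a network on $D$ with sources $S\cap D$ as follows.

- Join neighbouring sites of $D\setminus B_j$ by arrows in both directions.
- List the sites of each tile in some order, and put an arrow from each site to the next.
- Put an arrow to the first site of each tile from every site of $D\setminus B_j$ adjacent to that tile.

The terminals are the last sites of the tiles. A terminal lies in $\mathcal C$ exactly when its tile is contacted and entirely open.

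For a terminal $a$, choose a cube $\Lambda_s(z)$ in its tile, and let $F_a=\{\Lambda_s(z)\leftrightarrow B'\text{ in }D\}$. If $a\in\mathcal C$ and $F_a$ holds, then $S\leftrightarrow B'$ in $D$. The lemma follows from (7) and (H4). ∎

**Lemma 8 (corridors).** *Assume $\theta(t_0)>0$ and let $\varepsilon>0$. The following holds for all large $s$, and then for all large $n$. Let $y\in\mathbb Z^d$ and $y'=y+(10n+1)e$, where $e=\pm e_i$. Let $\Gamma$ be the set of sites within distance $4n$ of the segment $[y,y']$. If $W$ is at distance at least $n$ from $\Gamma$, and $D\supset\Gamma$ is finite, then*
$$P^\xi\big(S\leftrightarrow\Lambda_{2n}(y)\text{ in }D,\ S\not\leftrightarrow\Lambda_{2n}(y')\text{ in }D\big)\le\varepsilon .$$

*Proof.* Put $m=10+d$, and take $\delta$ from Lemma 7 applied with $\varepsilon/m$. By ergodicity, for large $s$ we have $P(\Lambda_s\not\leftrightarrow\infty)\le(\delta/2)^{d2^d}$. Let $R$ be given by Lemma 7, and let $n>\max(s,mR)$.

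The boundary of $\Lambda_n(z)$ is covered by the $d2^d$ *orthant faces*
$$\{w:\ w_i=z_i+\epsilon_in,\quad0\le\epsilon_k(w_k-z_k)\le n\text{ for }k\ne i\},\qquad 1\le i\le d,\ \epsilon\in\{\pm1\}^d .$$
By symmetry and positive association, $\Lambda_s(z)$ is connected in $\Lambda_n(z)$ to any given face with $P$-probability at least $1-\delta/2$. For large $n$, (H3) shows that the $P^\xi$-probability is at least $1-\delta$ whenever $\Lambda_n(z)\subset\Gamma$.

Let $B$ be a rectangle with centre $x$ and half-widths $b_1,\dots,b_d\ge n$. Fix a direction $i$, and let $z\in B^{+R}$. For $k\ne i$, choose $\epsilon_k$ to point from $z_k$ towards $x_k$. Every point $w$ of the face then satisfies $|w_k-x_k|\le b_k+R$. We use two choices of $\epsilon_i$.

- *Translation.* If $\epsilon_ie_i=e$, the face lies in $B'=B^{+R}+ne$.
- *Contraction.* Suppose $b_i\ge2n$, and let $\epsilon_i$ point towards $x_i$. Then $|w_i-x_i|\le b_i+R-n$. So the face lies in the rectangle $B'$ obtained from $B^{+R}$ by reducing its $i$-th half-width by $n$.

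Start from $\Lambda_{2n}(y)$. Make ten translations, followed by one contraction in each direction. The final rectangle is $\Lambda_{n+mR}(y+10ne)\subset\Lambda_{2n}(y')$.

At every step, $B^{+R}$ is centred on the segment and has half-widths at most $3n$. So all the cubes $\Lambda_n(z)$ lie in $\Gamma$, and Lemma 7 applies. Summing its bound over the $m$ steps proves the lemma. ∎

*Proof of Proposition 6.* Choose $\kappa>0$ with $1-7\kappa>p_c^{\rm site}(\mathbb Z^2)$. Take $s$ and $n$ from Lemma 8 with $\varepsilon=\kappa^2$, large enough that $(1-c)^{|S|}\le\kappa$ and $|\Gamma|\psi(n)\le\kappa$.

For $v\in\mathbb Z^2\times\{0\}^{d-2}$, put
$$y_v=(10n+1)v,\qquad Q_v=\Lambda_{5n}(y_v),\qquad O_v=\Lambda_{2n}(y_v).$$
The cubes $Q_v$ tile a slab. For neighbours $v,w$, let $\Gamma_{vw}$ be the corridor of Lemma 8 between $y_v$ and $y_w$. It lies in $Q_v\cup Q_w$ and is at distance more than $n$ from all the other cubes.

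We examine vertices one at a time, starting from $0$. At each later step we examine the first unexamined vertex, in a fixed order, that has a good neighbour. Examining $v$ means revealing $\eta$ on $Q_v$. Let $W$ be the whole revealed set after this step, and let $\xi$ be the revealed pattern. Declare $v$ *good* if

1. $S\leftrightarrow O_v$ in $W$, and
2. $P^\xi(S\leftrightarrow O_w\text{ in }W\cup\Gamma_{vw})\ge1-\kappa$ for every unexamined neighbour $w$ of $v$.

Let $P^-$ be $P$ conditioned on everything revealed before $v$ is examined. We show that $P^-(v\text{ is good})\geq1-6\kappa$.

*Condition 1 fails with probability at most $2\kappa$.* For $v=0$, it holds as soon as $S$ contains an open site. Otherwise, let $u$ be a good neighbour of $v$, and let $W_u$ be the set revealed just after $u$ was examined. At that time the event $\{S\leftrightarrow O_v\text{ in }W_u\cup\Gamma_{uv}\}$ had conditional probability at least $1-\kappa$. Everything revealed since then is at distance more than $n$ from $\Gamma_{uv}$. By (H3), this event has $P^-$-probability at least $1-2\kappa$, and it implies condition 1.

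*Condition 1 holds and condition 2 fails with probability at most $4\kappa$.* Let $w$ be an unexamined neighbour of $v$, and put $D=W\cup\Gamma_{vw}$. Before $v$ is examined, nothing within distance $n$ of $\Gamma_{vw}$ has been revealed. So Lemma 8 applies to $P^-$ and gives
$$\kappa\,P^-(\text{1 holds, 2 fails for }w)\le P^-(S\leftrightarrow O_v\text{ in }D,\ S\not\leftrightarrow O_w\text{ in }D)\le\kappa^2 .$$
Sum over the at most four choices of $w$.

Goodness is a fixed function of the revealed pattern, so we can run the same exploration under $P_t$. Apply (H5) to the sites of $Q_v$ in turn. For $t$ near $t_0$, the conditional law of $\eta$ on $Q_v$ changes by at most $\kappa$ in total variation, uniformly in $v$ and in the past. So under $P_t$, each examined vertex is good with conditional probability at least $1-7\kappa$.

By comparison with independent site percolation [GM, Lemma 1], there are infinitely many good vertices with positive probability. By condition 1, the finite set $S$ then meets an infinite cluster of the slab. ∎

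## 5. The three models

We check (H1)–(H5) at an arbitrary parameter $t_0$. Constants $c,C$ may depend on the model and on $t_0$.

By Theorem 5, (H4) holds if, on each finite set of sites, $P^\xi$ is realised by a $k$-mixing two-block system with $k$ uniform. A site may be controlled by several coordinates of its own, being open when all of them reach their thresholds. In that case we replace its vertex in the network by a directed chain of these coordinates.

The bounds in (H2)–(H5) pass to limits of finite-volume laws, after halving $\delta$ in (H4).

### 5.1 Poisson obstacles

Let $\mathcal K=\{K:\nu(K)>0\}$. For $K\in\mathcal K$ with $|K|\ge2$, let $Z_K$ be the indicator that no obstacle equals $K$. For singletons put $Z_K=1$.

Split the singleton obstacles at $x$ uniformly at random into independent Poisson families, one for each $K\in\mathcal K$ containing $x$. Let $X_{K,x}$ be the indicator that the family indexed by $K$ is empty. Put
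$$Y_{K,x}=Z_KX_{K,x},\qquad \eta_x=(Y_{K,x})_{K\ni x}.$$
Then $x$ is open exactly when all the coordinates of $\eta_x$ equal $1$.

The *cells* $(Z_K,(Y_{K,x})_{x\in K})$ are independent, and they remain so under $P^\xi$. Up to translation, there are only finitely many conditional laws of a cell. Each depends continuously on $u$ and gives positive probability to every pattern of the unconditioned $Y$'s. This gives (H2) and (H5). It also gives (H3), with $\psi(r)=0$ for $r>r_0$. Hypothesis (H1) follows from the symmetry of $\nu$, the finite range of dependence and Harris's inequality.

For (H4), keep the finitely many cells that matter, and take $\sigma^0=Z$ and $\sigma^1=Y$. Given $Z$, the $Y$'s are independent and stochastically increasing in $Z$. Given $Y$, the $Z$'s are independent. Moreover $Z_K=1$ unless all the $Y_{K,x}$ vanish, so $Z_K$ is stochastically increasing in $Y$. This is therefore a two-block system.

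Consider first a single cell. Resampling $Z$ and then $Y$ produces the maximal state with probability at least $c$, from any starting state. All atoms of the law of the cell have mass at least $c$. So, with $a=\mu(g)$ and $b=\|Tg-a\|_\infty$,
$$b\le C(1-c)^k\|g-a\|_2\le\tfrac18\|g-a\|_2$$
for a uniform large $k$. Since $Tg-a$ has mean zero, the binomial expansion gives
$$\mu\big((Tg)^8\big)\le a^8+256(a^6b^2+b^8)\le(a^2+64b^2)^4\le\|g\|_2^8 .$$
This is (5) for one cell. For several cells, $T$ is a tensor product of such operators, and (5) passes to tensor products by Minkowski's inequality. This proves (H4).

### 5.2 Gaussian fields

Take $\eta_x=\mathbf 1_{\varphi_x\ge h}$. The covariance is nonnegative and tends to zero at infinity. So the field is ergodic, and it is positively associated by Pitt's theorem [Pi]. This gives (H1).

For the other hypotheses, work in a large finite box $\Delta$, with $J$ restricted to $\Delta$. These finite-volume fields converge to $\varphi$. The conditioned law has density proportional to
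$$e^{-\frac12\langle\varphi,(I-J)\varphi\rangle}\prod_x\mathbf 1_{\varphi_x\in I_x},$$
where each $I_x$ is $\mathbb R$, $[h,\infty)$ or $(-\infty,h)$.

For an interval $I$, let $\nu_m^I$ be the law $N(m,1)$ conditioned on $I$. We use two facts about it.

**(G1)** *Its quantiles are increasing and $1$-Lipschitz in $m$.*

They increase because the likelihood ratio is monotone. After subtracting $m$, they are the quantiles of $N(0,1)$ conditioned on $I-m$, and these decrease in $m$. It follows also that translating $I$ by $\tau$ moves each quantile by at most $|\tau|$.

**(G2)** *We have $\int(d\nu_m^I/d\nu_{m'}^I)^2\,d\nu_{m'}^I\le e^{(m-m')^2}$.*

The logarithm of the left side is a second difference, with step $m-m'$, of $m\mapsto\log\int_Ie^{mx-x^2/2}dx$. The derivative of this function is the mean of $\nu_m^I$, which is $1$-Lipschitz by (G1).

*Finite energy.* Given the other coordinates, $\varphi_x$ has law $\nu^{I_x}_{m_x}$, where $m_x=\sum_yJ_{xy}\varphi_y$. By (G1),
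$$E|\varphi_x|\le C+\sum_yJ_{xy}E|\varphi_y|.$$
Hence $E|\varphi_x|$ and $E|m_x|$ are at most $C/(1-\rho)$. So $|m_x|$ is bounded by a constant with probability at least $1/2$, which gives (H2).

*Mixing and continuity.* We use Dobrushin's comparison argument. Run the single-site heat-bath chains for $P^\xi$ and $P^{\xi'}$, updating the same sites with the same quantiles. The joint chain is Feller and preserves the compact convex set of couplings of the two laws. So it has a stationary law which is a coupling $(\varphi,\varphi')$.

Put $D_x=E|\varphi_x-\varphi'_x|\le C$. Stationarity and (G1) give
$$D_x\le E|m_x-m'_x|\le\sum_yJ_{xy}D_y\qquad\text{for }x\notin W'\setminus W.$$
Consider the walk with jump weights $J$, killed with probability $1-\rho$ at each step. Iterating the display, for $x\notin W'$ we get
$$E|m_x-m'_x|\le C\,P_x(\text{the walk hits }W'\setminus W).$$
The probability that the two states at $x$ differ is at most $E|m_x-m'_x|$. The total length of the jumps of the walk has a finite $d$-th moment. So the walk travels distance $r$ with probability $o(r^{-d})$, and a union bound gives (H3).

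For (H5), use the same coupling for two levels $h,h'$ and one pattern $\xi$. Now $D_x\le|h-h'|+\sum_yJ_{xy}D_y$ for all $x$, so $D_x\le|h-h'|/(1-\rho)$. The states at $x$ differ with probability at most $|h-h'|+E|m_x-m'_x|\le C|h-h'|$.

*Gluing.* For each unordered pair $e=\{x,y\}\subset\Delta$, let
$$Y_e=\sqrt{J_{xy}}\,(\varphi_x+\varphi_y)+G_e,$$
where the $G_e$ are independent standard normal variables. Put $\rho_x=\sum_{y\in\Delta}J_{xy}$ and $X_x=\sqrt{1+\rho_x}\,\varphi_x$. The terms $\varphi_x\varphi_y$ cancel in the joint density of $\sigma=(X,Y)$. This density is proportional to
$$\exp\big(-\tfrac12|X|^2-\tfrac12|Y|^2+\langle Y,\Theta X\rangle\big)$$
on a product of intervals, where $(\Theta X)_e=\sqrt{J_{xy}}(\varphi_x+\varphi_y)$ and $|\cdot|$ is the Euclidean norm.

The matrix $\Theta$ has nonnegative entries, so $(X,Y)$ is a two-block system. Also
$$|\Theta X|^2\le2\sum_x\rho_x\varphi_x^2\le b^2|X|^2,\qquad b^2:=\frac{2\rho}{1+\rho}<1 .$$

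Let $B$ be an event. Write $T\mathbf 1_B=(E_0E_1)^{k-1}E_0g$, where $g=E_1\mathbf 1_B$ is a function of $X$ with values in $[0,1]$. Run the first $2k-2$ block updates from two states $\sigma,\sigma'$, using common quantiles. By (G1), the parameter vectors $m,m'$ of the next update of $X$ satisfy $|m-m'|\le b^{2k-1}|\sigma-\sigma'|$.

Apply Cauchy–Schwarz, (G2) and $g^2\le g$ to that update. Then average over the coupling, using Jensen's inequality. We obtain the Harnack inequality
$$\big(T\mathbf 1_B(\sigma)\big)^2\le T\mathbf 1_B(\sigma')\,\exp\big(b^{2k}|\sigma-\sigma'|^2\big). \tag{8}$$

Suppose $\mu(B)\le\delta\le1/16$. The set $\Omega=\{T\mathbf 1_B\le2\delta\}$ has measure at least $1/2$. If $T\mathbf 1_B(\sigma)>\delta^{1/4}$, then (8) gives
$$\operatorname{dist}(\sigma,\Omega)^2\ge\tfrac14\,b^{-2k}\log(1/\delta).$$

The law $\mu$ has a density $e^{-V}$ on a convex set, with $\nabla^2V\ge(1-b)I$. The standard concentration bound for such laws [Ld, Chapter 2] is
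$$\mu(\operatorname{dist}(\sigma,\Omega)\ge r)\le2e^{-(1-b)r^2/4}.$$
Choose $k$ with $(1-b)b^{-2k}\ge48$. Then $\mu(T\mathbf 1_B>\delta^{1/4})\le2\delta^3\le\delta^2$. This proves (4), and hence (H4).

### 5.3 The Ising model

Take $\eta$ to be the spin configuration. We use two published results.

**Strong spatial mixing** [DSS]. For $\beta<\beta_c(d)$ there are $C,c>0$, independent of the external field, with the following property. In any finite region, two boundary conditions that agree within distance $r$ of a site $x$ give laws of $\eta_x$ that differ by at most $Ce^{-cr}$.

**Entropy factorisation** [CP]. Let $\mu_V^\tau$ be the Gibbs law in $V$ with boundary condition $\tau$. Suppose that, for all finite $\Delta\subset V$ and all $\tau,\tau'$ differing at a single site $x$,
$$\Big|\frac{\mu_V^{\tau'}(\eta_\Delta)}{\mu_V^{\tau}(\eta_\Delta)}-1\Big|\le Ce^{-c\operatorname{dist}(x,\Delta)} . \tag{9}$$
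Then there is $C_1>1$, independent of $V$ and $\tau$, such that under $\mu=\mu_V^\tau$, for all $f\geq0$,
$$\operatorname{Ent}f\le C_1\big(\mu[\operatorname{Ent}_{\rm even}f]+\mu[\operatorname{Ent}_{\rm odd}f]\big). \tag{10}$$
Here the entropies on the right are taken over one sublattice, conditionally on the other.

Strong spatial mixing gives uniqueness of the Gibbs measure. Together with the FKG inequality, this gives (H1). Hypothesis (H2) is immediate. Coupling the spins of $\Lambda$ one at a time gives (H3), with $\psi(r)=Ce^{-cr}$. For (H5), the law of $\eta_x$ is within $Ce^{-cr}$ of its law in $\Lambda_r(x)$ with plus boundary condition and the same pinned spins. The latter is one of finitely many continuous functions of $h$.

For (H4), we first check (9). Let $\tilde\mu$ be the Gibbs law in $V\cup\{x\}$. By Bayes' formula, the ratio in (9) equals
$$\frac{\tilde\mu(\eta_x=\tau'_x\mid\eta_\Delta)}{\tilde\mu(\eta_x=\tau'_x)}\cdot\frac{\tilde\mu(\eta_x=\tau_x)}{\tilde\mu(\eta_x=\tau_x\mid\eta_\Delta)} .$$
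Each factor is $1+O(e^{-c\operatorname{dist}(x,\Delta)})$, by strong spatial mixing and finite energy. So (10) holds.

In finite volume, $P^\xi$ is a law $\mu_V^\tau$. Its even and odd spins form a two-block system. By the chain rule for entropy, (10) says
$$\operatorname{Ent}(E_0f)+\operatorname{Ent}(E_1f)\le q\operatorname{Ent}f,\qquad q=2-1/C_1\in(1,2). \tag{11}$$

We pass to hypercontractivity by the usual duality. Take positive functions $g_0(\sigma^0)$ and $g_1(\sigma^1)$, and put $f=g_0g_1/\mu(g_0g_1)$. The variational formula for entropy gives
$$q\,\mu(f\log g_i)\le\operatorname{Ent}(E_{1-i}f)+\log\mu(g_i^q),\qquad i=0,1.$$
Adding these inequalities and using (11) gives $\mu(g_0g_1)\le\|g_0\|_q\|g_1\|_q$. Therefore $\|E_0E_1g\|_{q/(q-1)}\le\|g\|_q$.

Apply this to $g^{p/q}$ and use Jensen's inequality. For all $p\geq q$ we get
$$\|E_0E_1g\|_{p/(q-1)}\le\|g\|_p .$$
Iterating from $p=2$ gives (5) as soon as $(q-1)^k\le1/4$. This proves (H4).

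### 5.4 Proof of Theorem 1

Proposition 6 now applies to each model at each parameter, which gives the statement about slabs. In particular, the set $\{t:\theta(t)>0\}$ is open. It therefore does not contain its endpoint $t_c$, so $\theta(t_c)=0$.

Finally, $\theta$ is the infimum of the continuous functions $t\mapsto P_t(0\leftrightarrow\partial\Lambda_n)$, so it is upper semicontinuous. Since $\theta\ge0$ and $\theta(t_c)=0$, it is continuous at $t_c$. ∎
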